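\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\B}{\mathcal B}
\newcommand{\A}{\mathcal A}
\newcommand{\Oo}{\mathcal O}
\newcommand{\w}{\mathbf w}

\newtheorem{dfn}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rems}{Remarks}
\renewcommand{\qedsymbol}{$\blacksquare$}

\begin{document}

\title{Closed galleries and a rigidity theorem for tensor products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a complex simple group. We show that the fibres of the
Bott-Samelson morphisms, viewed as varieties of closed galleries, induce
a stratification by log canonical centres on the quotients by $G$ of
products of flag varieties. Invariants extend from the strata, and the
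smallest strata are given by galleries with $\mathrm{rk}(G)$ bends. We
deduce a form of Fulton's conjecture in all types: if a tensor product
multiplicity is $1$ after one explicit dilation of the weights, then it
is at most $1$ after every dilation.
\end{abstract}

\section{Introduction}

We apply the gallery description of Bott-Samelson fibres, due to
Contou-Carr\`ere [CC] and Gaussent [G], to the multiplicities in tensor
products. Galleries in the affine building are a familiar tool for this
problem [GL], [KM]. Ours lie in the spherical building, and it is the
geometry of the fibres that we use.

Let $G$ be a simply connected simple group over $\mathbb C$, with root
lattice $Q$. Let $k$ be the least common multiple of the coefficients of
the highest root. Thus $k=1$ in type $A$, $k=2$ in types $B,C,D$, and
$k=6,12,6,12,60$ for $G_2,F_4,E_6,E_7,E_8$. Given $n\geq3$ dominant
weights $\la=(\la_1,\dots,\la_n)$ with sum in $Q$, put
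$$c(\la)=\dim\big(V(\la_1)\otimes\cdots\otimes V(\la_n)\big)^G .$$
In type $A$, Fulton conjectured that $c(\la)=1$ implies $c(d\la)=1$ for
all $d\geq1$. This was proved by Knutson, Tao and Woodward [KTW], and
geometrically by Belkale [Be]. The statement is false for general $G$.
Belkale, Kumar and Ressayre [BKR] found an analogue whose hypothesis bears
on an intersection number of Schubert varieties. We obtain one whose
hypothesis bears on the multiplicity itself (Theorem 3, section 4).

\bigskip
{\bf Theorem.} {\it Suppose that $c(d\la)\neq0$ for some $d\geq1$. Then
either $c(d\la)\leq1$ for all $d\geq 1$, or $c(dk\la)\geq d$ for all
$d\geq 1$. In the second case $c(dk\la)\geq d+1$ if the $\la_i$ are
regular. In particular,
$$c(2k\la)=1\quad\Longrightarrow\quad c(d\la)\leq1\ \hbox{ for all }d\geq1,$$
and for regular weights it suffices that $c(k\la)=1$.}
\bigskip

This follows from a structure theorem for the quotient
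$M=(G/B)^n/\!/_{\la}G$ (Theorem 1). Place the $n$ flags on a circle and
bound the relative position of each pair of neighbours. The resulting
varieties are swept out by closed galleries, that is, by fibres of
Bott-Samelson morphisms for words that need not be reduced. Such fibres
are in general reducible and of excessive dimension. We show that these
defects disappear on the stable locus, and that one obtains strata of
every dimension in $M$, from which invariants extend.

Several ingredients have antecedents. The cyclic boundary divisor is the
one of Goncharov and Shen [GS]. The model for our stratification is the
one by Richardson varieties and their projections [KLS], [KS]. Looking for
an extremal point with controlled denominators is the idea of Knutson and
Tao [KT]. The rigid galleries of section 4 are a counterpart of the paths
folded along a basis of roots in the proof of saturation in type $D$ [O].
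The non-vanishing of $c(k\la)$ is obtained along the way. For earlier
saturation theorems see [KT], [KM] (factor $k^2$), and [BeK], [S], [HS],
[O] (classical groups). We do not settle the conjecture of Kapovich and
Millson that the saturation factor is $1$ in type $E$.

In $\S2$ we collect the facts we need on quotients, galleries and log
canonical pairs. In $\S3$ we study the varieties of closed galleries. In
$\S4$ we pass to the quotient and prove the theorems.

\section{Preliminaries}

\subsection{The Quotient}

Fix a Borel subgroup $B=TU$, with Weyl group $W$ and weight lattice $P$.
Put $\B=G/B$, $N=\dim\B$ and $r=\dim T$. For $\chi\in P$ let $L(\chi)$ be
the equivariant line bundle on $\B$ whose space of sections is $V(\chi)^*$
when $\chi$ is dominant. On $X=\B^n$ put
$L_\la=L(\la_1)\boxtimes\cdots\boxtimes L(\la_n)$, and let
$$R=\bigoplus_{d\geq0}R_d,\qquad R_d=H^0(X,L_\la^d)^G,\qquad
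M=\mathrm{Proj}\,R .$$
So $R$ is a domain and $\dim R_d=c(d\la)$. {\it From now on,
$\sum\la_i\in Q$ and $R\neq R_0$.} We call $\la$ regular if every $\la_i$
is regular.

The bundle $L_\la$ comes from an ample bundle on a product $X_\la$ of
partial flag varieties, and $M$ is the corresponding quotient of $X_\la$.
We write $X^{ss}(\la)\subset X$ for the inverse image of the semistable
set. Recall that, for an ample bundle on a normal projective variety, an
invariant section over the semistable set is integral over the ring of
invariants, and so extends to the whole variety.

The next lemma is a standard descent argument (compare [Ku08]).

\begin{lem}
The restriction of $L_\la^k$ to $X^{ss}(\la)$ is the pull-back of an ample
line bundle $\A$ on $M$, and $H^0(M,\A^d)=R_{dk}$ for $d\geq1$.
\end{lem}

\begin{proof}
The adjoint group acts on $L_\la$, since $\sum\la_i\in Q$. By Kempf's
descent lemma, we must check that the stabiliser of a semistable point $x$
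of $X_\la$ acts trivially on the fibre of $L_\la^k$. It is enough to treat
a semisimple element $s$ of this stabiliser.

Let $H$ be the connected centraliser of $s$ in the adjoint group. Each of
the $n$ parabolic subgroups forming $x$ has a maximal torus containing
$s$. This is a maximal torus of $H$, so it contains the centre $Z(H)$.
Hence $s\in Z(H)$ and $Z(H)$ fixes $x$. The torus $Z(H)^\circ$ acts
trivially on the fibre, because $x$ is semistable. Up to conjugation, the
root system of $H$ has a basis which is a proper subset of the extended
Dynkin diagram. The group $Z(H)/Z(H)^\circ$ is then cyclic, of order the
greatest common divisor of the labels of the omitted nodes [So, $\S2$].
This order divides $k$.
\end{proof}

Consider the finitely many linear forms
$$\varphi(\la)=\sum_{i=1}^n\langle v_i\la_i,\omega^\vee\rangle,\qquad
v_i\in W,\quad \omega^\vee\hbox{ a fundamental coweight}.$$
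By the Hilbert-Mumford criterion, a point $F\in X$ is semistable if and
only if $\varphi(\la)\leq0$ for all $\varphi$ in a subset that depends
only on $F$. For regular $\la$, it is stable if and only if these
inequalities are strict (see [Ku14]). We call $\la$ {\it generic} if it is
regular and no $\varphi$ vanishes at $\la$.

The weights having semistable points span a convex cone with non-empty
interior. Indeed, as $n\geq3$, the Lie algebra of a compact form of $G$
contains $n$ regular elements with sum zero and with zero common
centraliser. The sum map on the product of their orbits is a submersion at
this point, so all nearby products of orbits also contain a point of sum
zero. One concludes by the Kempf-Ness theorem.

Choose a generic integral point $\mu_0$ of this cone with sum in $Q$, and
put $\mu=m\la+\mu_0$ with $m$ large. If $\la$ is already generic, take
$\mu=\la$ instead. In both cases $\mu$ is generic, and $\varphi(\mu)$ has
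the sign of $\varphi(\la)$ whenever $\varphi(\la)\neq0$. Hence
$$\emptyset\neq X^s:=X^{ss}(\mu)\subset X^{ss}(\la).$$
All the points of $X^s$ are stable for $\mu$. The geometric quotient
$Y=X^s/G$ is normal and projective, and there is a surjective morphism
$f:Y\to M$.

\begin{lem}
We have $H^0(X^s,L_\la^d)^G=R_d$ for all $d\geq0$. Consequently
$f_*\Oo_Y=\Oo_M$.
\end{lem}

\begin{proof}
Let $\sigma\in H^0(X^s,L_\la^d)^G$, and let $\sigma_0$ be a non-zero
invariant section of some $L_\mu^a$, $a\geq 1$. For each $b\geq0$ the
weight $a\mu+bd\la$ is regular, with semistable set $X^s$. So
$\sigma_0\sigma^b$ extends to $X$. Since $b$ is arbitrary, $\sigma$ has no
pole. It follows that $H^0(Y,f^*\A^d)=H^0(M,\A^d)$ for all $d\geq1$, which
gives the last assertion.
\end{proof}

\subsection{Galleries}

We regard the points of $\B$ as the chambers of the building, with base
chamber $C=B$. Let $O_w\subset\B\times\B$ be the $G$-orbit of $(B,wB)$.
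For any word $\tau=(s_1,\dots,s_\ell)$ in the simple reflections, the
Bott-Samelson variety $\hat\Sigma(\tau)$ consists of the galleries
$(E_0=C,E_1,\dots,E_\ell)$ with $(E_{j-1},E_j)\in\overline O_{s_j}$. The
morphism $\pi:\hat\Sigma(\tau)\to\B$ sends a gallery to $E_\ell$. The
galleries in $\pi^{-1}(C)$ are called {\it closed}. A gallery is
{\it strict} if $E_{j-1}\neq E_j$ for all $j$.

Let $\g=(C_0=C,\dots,C_\ell)$ be a gallery of type $\tau$ in the apartment
of $T$, and let $\pm\be_j$ be the roots of its $j$-th wall. The index $j$
is a {\it bend} if $C_{j-1}=C_j$, and a {\it crossing} otherwise. It is
{\it load-bearing} if the $j$-th wall separates $C_j$ from $C$.

We use the following description [G, $\S3$]. There is a chart around $\g$
with coordinates $x_1,\dots,x_\ell$, where $x_j$ has weight $\pm\be_j$
under $T$. The galleries sent to $\g$ by the retraction of centre $C$ form
a $B$-stable cell, defined in this chart by $x_j=0$ for $j$ not
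load-bearing. In the chart, $E_{j-1}=E_j$ holds if and only if $j$ is a
bend and $x_j=0$.

Suppose that $\g$ is closed. Only $C$ retracts onto $C$, so the whole cell
lies in $\pi^{-1}(C)$. Let $D_\g$ be the set of its strict galleries. It
is empty unless every bend is load-bearing. Exactly half of the crossings
lead away from $C$. Thus, if $D_\g\neq\emptyset$ and $\g$ has $a$ bends,
\begin{equation}\label{cell}
D_\g\simeq(\mathbb C^*)^a\times\mathbb C^b,\qquad a+2b=\ell .
\end{equation}
These pieces are the analogues of those of Deodhar [Deo].

\subsection{Log Canonical Pairs}

We follow the terminology of [Ko]. By a {\it centre} of a log canonical
pair $(V,\Delta)$ we mean a log canonical centre or $V$ itself. We need
the following special case of the adjunction and vanishing theorem of
Ambro and Fujino for quasi-log canonical pairs ([A, $\S4$]; [F, Chapter 6,
in particular Theorem 6.3.5]).

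\begin{prop}
Let $(V,\Delta)$ be log canonical, with $K_V+\Delta\sim_{\mathbb Q}0$. Let
$h:V\to V'$ be a projective morphism with $h_*\Oo_V=\Oo_{V'}$. Let
$S\subset V'$ be a union of images of centres, with its reduced structure.

i) $S$ is seminormal.

ii) If $V'$ is projective and $\A$ is an ample line bundle on $V'$, then
$H^0(V',\A)\to H^0(S,\A)$ is surjective and $H^i(S,\A)=0$ for $i>0$.
\end{prop}

\begin{lem}
Let $V$ be a smooth irreducible $G$-variety with finite stabilisers,
having a geometric quotient $V\to V/G$ which is an affine morphism. Let
$\Delta$ be a $G$-stable reduced divisor such that $(V,\Delta)$ is log
canonical and $\omega_V(\Delta)$ has an invariant section without zeros.
Then there is a log canonical pair $(V/G,\Delta')$, with
$K_{V/G}+\Delta'\sim_{\mathbb Q}0$, whose centres are the images of those
of $(V,\Delta)$.
\end{lem}

\begin{proof}
By Luna's theorem, $V/G$ is covered in the \'etale topology by quotients
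$V_0/\Gamma$, with $\Gamma$ finite and $G\times V_0\to V$ \'etale. The
pair $(V_0,\Delta|_{V_0})$ is therefore log canonical, and its centres are
the components of the traces of those of $(V,\Delta)$. The ramification
formula defines $\Delta'$ so that each $V_0\to V_0/\Gamma$ is crepant. A
finite crepant morphism preserves log canonicity and maps the centres onto
the centres [Ko, $\S2.3$]. Contract the given section with a generator of
$\bigwedge^{\dim G}\mathfrak g$. This gives compatible $\Gamma$-invariant
generators of the sheaves $\omega_{V_0}(\Delta|_{V_0})$, and a common
power of them descends to $V/G$.
\end{proof}

Let $D\subset\B\times\B$ be the reduced complement of the open orbit
$O_{w_0}$. It is the divisor of an invariant section of
$L(\rho)\boxtimes L(\rho)$, where $\rho$ is the half-sum of the positive
roots. The following fact is well known (see [KS]).

\begin{lem}
The pair $(\B\times\B,D)$ is log canonical, and its centres are the
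varieties $\overline O_w$, $w\in W$.
\end{lem}

\begin{proof}
The pair is a locally trivial family with fibre $(\B,\partial)$, where
$\partial$ is the union of the Schubert divisors. Let
$\pi:\hat\Sigma\to\B$ be the Bott-Samelson resolution for a reduced word
of $w_0$. The non-strict galleries form a simple normal crossing divisor
$\hat\partial$, and [BrK, $\S2.2$]
$$\omega_{\hat\Sigma}(\hat\partial)\simeq\pi^*L(-\rho)\simeq
\pi^*\big(\omega_\B(\partial)\big).$$
So $K_{\hat\Sigma}+\hat\partial-\pi^*(K_\B+\partial)$ is exceptional and
linearly trivial, hence zero. The centres are thus the images of the
intersections of components of $\hat\partial$. These images are all the
Schubert varieties.
\end{proof}

\section{The Varieties of Closed Galleries}

Indices are now taken modulo $n$. For $\w=(w_1,\dots,w_n)\in W^n$ put
$\ell(\w)=\sum\ell(w_i)$ and
$$X_\w=\{F\in X:\ (F_i,F_{i+1})\in\overline O_{w_i}\hbox{ for all }i\}.$$
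Let $X_\w^\circ$ be the open subset where $(F_i,F_{i+1})\in O_{w_i}$ for
all $i$. Let $\tau$ be a concatenation of reduced words for
$w_1,\dots,w_n$. Then $X_\w$ is the image of $G\times^B\pi^{-1}(C)$ under
the map that retains $n$ of the chambers of a gallery. Two chambers in
position $w_i$ are joined by a unique strict gallery of the chosen type.
This gives a partition into locally closed subsets
\begin{equation}\label{pieces}
X_\w^\circ=\coprod_{\g\ \mathrm{closed}}G\times^BD_\g .
\end{equation}

\subsection{Transversality}

Let $\Delta$ be the sum of the pull-backs of $D$ by the $n$ maps
$F\mapsto(F_i,F_{i+1})$. Each factor of $X$ occurs twice and
$\omega_\B=L(-2\rho)$, so $\omega_X(\Delta)$ is equivariantly trivial.

The pair $(X,\Delta)$ is not log canonical in general. For $SL_2$, the
divisor $\Delta$ has $n$ branches through the diagonal, which has
codimension $n-1$. The obstruction turns out to be the presence of
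unipotent automorphisms. Let $\mathfrak b_i\supset\mathfrak n_i$ be the
Borel subalgebra of $F_i$ and its nilradical, and consider the $G$-stable
open set
$$X'=\{F\in X:\ \mathfrak n_1\cap\cdots\cap\mathfrak n_n=0\}.$$

\begin{prop}
i) Each non-empty $X_\w\cap X'$ is normal with rational singularities, of
pure dimension $\ell(\w)$, and $X_\w^\circ\cap X'$ is dense in it.

ii) The pair $(X',\Delta)$ is log canonical. Its centres are the
irreducible components of the varieties $X_\w\cap X'$.

iii) We have $X^s\subset X'$. If $\la$ is regular, then
$X^{ss}(\la)\subset X'$.
\end{prop}

\begin{proof}
We claim that the morphism
$$\Psi:G^n\times X'\to(\B\times\B)^n,\qquad
(g,F)\mapsto(g_iF_i,\,g_iF_{i+1})_{1\leq i\leq n},$$
is smooth. By equivariance we may check this at $g=1$. Through the Killing
form, a covector at $\Psi(1,F)$ is a family
$(a_i,b_i)\in\mathfrak n_i\oplus\mathfrak n_{i+1}$. Suppose that it
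vanishes on the image of $d\Psi$. Moving $g_i$ gives $a_i+b_i=0$, and
moving $F_i$ gives $a_i+b_{i-1}=0$. So all the $a_i$ are equal. They lie
in $\bigcap\mathfrak n_i=0$, which proves the claim.

The inverse image of $\prod\overline O_{w_i}$ under $\Psi$ is
$G^n\times(X_\w\cap X')$. Its codimension is $nN-\ell(\w)$. Schubert
varieties are normal with rational singularities, so i) follows. The
pull-back of the sum of the $n$ copies of $D$ is $G^n\times\Delta$, so ii)
follows from Lemma 4.

Let $\la$ be regular and $F\in X^{ss}(\la)$. The closure of $GF$ contains
an orbit that is closed in $X^{ss}(\la)$. The stabiliser of a point of
this orbit is reductive and lies in a Borel subgroup, so its identity
component is a torus. That orbit is therefore in $X'$. As $X'$ is open and
$G$-stable, $F\in X'$. The same argument applies to $\mu$.
\end{proof}

\subsection{Strata and Monodromy}

\begin{dfn}
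A {\em stratum} of type $\w$ is an irreducible component $Z$ of
$X_\w\cap X^s$. We put $Z^\circ=Z\cap X^\circ_\w$, and we denote by $M_Z$
the image of $Z$ in $M$.
\end{dfn}

A stratum is $G$-stable, and $M_Z=f(Z/G)$ is closed in $M$. By
Proposition 2, $Z$ is a normal connected component of $X_\w\cap X^s$.
Hence $Z\setminus Z^\circ$ is a union of smaller strata, and
\begin{equation}\label{dim}
\dim Z/G=\ell(\w)-2N-r .
\end{equation}
By (\ref{cell}) and (\ref{pieces}), every stratum is a rational variety.

The next proposition will force a stratum to have a boundary.

\begin{prop}
Let $Z$ be a stratum of type $\w$, and put $w=w_1\cdots w_n$.

i) On $Z^\circ$, the bundle $L_\la$ is equivariantly isomorphic to
$pr_1^*L(\la_\w)$, where
$$\la_\w=\la_1+w_1\la_2+\cdots+w_1\cdots w_{n-1}\la_n .$$

ii) If $w$ fixes no non-zero weight, then a positive power of $L_\la$ has
an invariant section on $Z^\circ$ without zeros.

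iii) If $w$ fixes a non-zero weight, then $Z^\circ$ carries a non-constant
invariant regular function without zeros.
\end{prop}

\begin{proof}
Comparing characters of the stabiliser of $(B,vB)$, we see that
$pr_2^*L(\chi)\simeq pr_1^*L(v\chi)$ on $O_v$. This gives i). Going once
around the circle, we also get $pr_1^*L(\chi)\simeq pr_1^*L(w\chi)$ on
$Z^\circ$. In case ii) the lattice $(w-1)P$ has finite index in $P$, so it
contains a positive multiple of $\la_\w$. This proves ii).

Let $\widetilde O_v$ be the inverse image of $O_v$ in $(G/U)^2$, and fix a
representative $\dot v$ of $v$. There is a smooth morphism
$\widetilde O_v\to T$ sending $(gU,g'U)$ to the element $t$ such that
$g^{-1}g'\in U\dot v\,t\,U$. On the inverse image
$\widetilde Z\subset(G/U)^n$ of $Z^\circ$, which is irreducible, we obtain
a $G$-invariant morphism
$$(t_1,\dots,t_n):\widetilde Z\to T^n .$$

This morphism is smooth. To see it, define $\Psi$ as before with $G/U$ in
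place of $\B$. The cotangent spaces $\mathfrak n_i$ become
$\mathfrak b_i$, and the same computation shows that $\Psi$ is smooth
wherever $\bigcap\mathfrak b_i=0$. This holds over $X^s$, where the
stabilisers are finite. It remains to restrict $\Psi$ over
$\prod\widetilde O_{w_i}$ and to compose with the map to $T^n$.

Now let $w\chi=\chi\neq0$, and put $\chi_i=(w_1\cdots w_i)^{-1}\chi$, so
that $\chi_0=\chi_n=\chi$. The function $u=\prod_{i=1}^n\chi_i(t_i)$ is
not constant, since $(t_1,\dots,t_n)$ is dominant. Multiply the $i$-th
point of $G/U$ on the right by $h\in T$. This multiplies
$\chi_{i-1}(t_{i-1})$ by $\chi_{i-1}(h)$, and $\chi_i(t_i)$ by
$(w_i\chi_i)(h)^{-1}=\chi_{i-1}(h)^{-1}$. Hence $u$ descends to $Z^\circ$.
\end{proof}

\section{The Stratification of the Quotient}

\begin{thm}
i) If $S\subset M$ is a reduced union of varieties $M_Z$ and $d\geq1$,
then $R_{dk}\to H^0(S,\A^d)$ is surjective and $H^i(S,\A^d)=0$ for $i>0$.

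ii) Each $M_Z$ is unirational. If $\dim M_Z=e\geq1$, there is a stratum
$Z'\subset Z$ with $\dim M_{Z'}=e-1$. In particular, there are varieties
$M_Z$ of every dimension from $0$ to $\dim M$.

iii) Suppose that $\la$ is regular. Then each $M_Z$ is normal with
rational singularities. Moreover, if $\Sigma$ is the reduced closure in
$X^{ss}(\la)$ of a union of strata, then
$$R_d\to H^0(\Sigma,L_\la^d)^G$$
is surjective for every $d\geq1$.
\end{thm}

\begin{proof}
i) By Proposition 2, Lemma 3 applies to $(X^s,\Delta)$. It gives a log
canonical pair on $Y$ whose centres are the $Z/G$. By Lemmas 1 and 2, we
may then apply Proposition 1 to $f$.

\medskip
ii) Unirationality holds because $Z$ is rational. Replace $Z$ by a minimal
stratum contained in it whose image has dimension $e$. Then the image of
$Z\setminus Z^\circ$ has dimension at most $e-1$, and we must show that
equality holds. Suppose, on the contrary, that this image is empty or has
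dimension at most $e-2$.

Let $Z/G\to S\to M_Z$ be the Stein factorisation. The variety $S$ is
normal and projective, of dimension $e$, and $\A$ is ample on it. Let
$S^\circ\subset S$ be the complement of the image of $Z\setminus Z^\circ$.
The inverse image of $S^\circ$ in $Z$ lies in $Z^\circ$. So an invariant
section of $L_\la^{dk}$ on $Z^\circ$, for any $d\in\mathbb Z$, gives a
section of $\A^d$ on $S^\circ$. This section extends to $S$, since
$S\setminus S^\circ$ contains no divisor.

In case ii) of Proposition 3, apply this to a suitable power of the
section found there and to its inverse. A positive power of $\A$ is then
trivial on $S$, which is impossible as $e\geq1$. In case iii), apply it
with $d=0$. We get a non-constant regular function on $S$, which is
impossible as well. Finally, $X^s$ is itself a stratum, and its image is
$M$.

\medskip
iii) The closure $\overline Z$ of $Z$ in $X^{ss}(\la)$ is an irreducible
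component of $X_\w\cap X^{ss}(\la)$. By Proposition 2 it is normal with
rational singularities. So is $M_Z=\overline Z/\!/G$, by Boutot's theorem
[Bo].

Let $p:V\to X^s$ be the total space of $L_\la^{-1}$, and let $\Delta_V$ be
the sum of $p^*\Delta$ and of the zero section. The pair $(V,\Delta_V)$ is
log canonical, and the $p^{-1}(Z)$ are among its centres. Since
$\omega_V(\Delta_V)=p^*(\omega_X(\Delta))$, Lemma 3 applies to it. By
Lemma 2, the ring of regular functions on $V/G$ is $R$. The morphism
$V/G\to\mathrm{Spec}\,R$ is projective, because $V/G$ is finite over the
total space of $f^*\A^{-1}$, which is projective over
$\mathrm{Spec}\bigoplus_d R_{dk}$.

Let $I\subset R$ be the ideal of the invariants that vanish on $\Sigma$.
It is the ideal of a union of images of centres $p^{-1}(Z)$. By
Proposition 1, the ring $R/I$ is seminormal. It is a graded subring of the
reduced ring $\bigoplus_d H^0(\Sigma,L_\la^d)^G$.

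The two rings agree in large degrees. Indeed, let $q:X^{ss}(\la)\to M$ be
the quotient map. For $0\leq j<k$, the morphism of coherent sheaves
$(q_*L_\la^j)^G\to(q_*(L_\la^j|_\Sigma))^G$ is surjective. It becomes
surjective on global sections after twisting by any large power of $\A$.

Let $\sigma\in H^0(\Sigma,L_\la^d)^G$ with $d\geq1$, and suppose that
$\sigma\notin R/I$. There is then a largest $a$ such that
$\sigma^a\notin R/I$. The square and the cube of $\sigma^a$ lie in $R/I$,
contrary to seminormality.
\end{proof}

Apply part ii) with $\mu$ in place of $\la$, so that $M=Y$. It shows that
every stratum contains a stratum which is a single $G$-orbit. We call such
a stratum {\it rigid}. The rigid strata are controlled by galleries in the
apartment.

\begin{thm}
Let $Z=GF$ be a rigid stratum of type $\w$, with $F_1=C$. Let $\g$ be the
retraction of the strict closed gallery through $F_1,\dots,F_n$.

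i) The gallery $\g$ has length $2N+r$ and exactly $r$ bends. The roots of
these bends are linearly independent.

ii) Let $Q_\g\subset Q$ be the lattice spanned by these roots, and suppose
that $\la$ is regular. For $d\geq1$, there is an element of $R_d$ that
does not vanish at $F$ if and only if $d\la_\w\in Q_\g$.

iii) If $\la$ is generic, then $c(\la)$ is at least the number of rigid
strata for which $\la_\w\in Q_\g$.
\end{thm}

\begin{proof}
The length is given by (\ref{dim}). Since $Z$ is open in $X_\w$, the orbit
$BF$ is open in $D_\g$. It has dimension $N+r$. With the notation of
(\ref{cell}), we get $a+b=N+r$ and $a+2b=2N+r$. Hence $a=r$ and $b=N$.

The $r$ coordinates attached to the bends are invertible functions on
$D_\g$. As $B$ is connected, they are eigenvectors of $B$. So $B$ acts on
the target of the projection $D_\g\to(\mathbb C^*)^r$ through the roots of
the bends. It has a dense orbit there, so these roots are independent.
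This proves i).

Let $\Gamma\subset B$ be the stabiliser of $F$. It is finite, so it embeds
in $T=B/U$. Its image lies in the subgroup $T_\g$ of $T$ on which $Q_\g$
is trivial. Conversely, the fibre of the projection through $F$ is an
affine space of dimension $N$, stable under $T_\g U$. The orbit $UF$ has
dimension $N$, and it is closed in this fibre because $U$ is unipotent. So
it is the whole fibre. Thus for each $t\in T_\g$ there is a $u\in U$ with
$u^{-1}t\in\Gamma$, and the image of $\Gamma$ is exactly $T_\g$.

By Proposition 3 i), $\Gamma$ acts trivially on the fibre of $L_\la^d$ at
$F$ if and only if $d\la_\w\in Q_\g$. This condition is therefore
necessary in ii). If it holds, $L_\la^d$ has a non-zero invariant section
$\sigma$ on $Z$. As $F$ is semistable for $\la$, a power of $\sigma$ is
the restriction of an element of $R$. The closure $\overline Z$ of $Z$ in
$X^{ss}(\la)$ is normal, so $\sigma$ is regular on $\overline Z$. It
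extends to $X$ by Theorem 1 iii). This proves ii).

If $\la$ is generic, the rigid strata are disjoint closed subsets of
$X^{ss}(\la)=X^s$. Applying Theorem 1 iii) to their union gives iii).
\end{proof}

We now come to the result announced in the introduction.

\begin{thm}
We have $c(dk\la)\geq1$ for all $d\geq1$, and one of the following holds.

i) $M$ is a point, and $c(d\la)\leq1$ for all $d\geq1$.

ii) $\dim M\geq1$, and $c(dk\la)\geq d$ for all $d\geq1$. If moreover
$\la$ is regular, then $c(dk\la)\geq d+1$.
\end{thm}

\begin{proof}
By Theorem 1 ii), some $M_Z$ is a point. By Theorem 1 i), there is an
element of $R_k$ that does not vanish at this point. Its powers give the
first assertion.

If $M$ is a point, the ratio of two non-zero elements of $R_d$ is a
rational function on $M$, hence a constant. This gives i).

Suppose that $\dim M\geq1$. By Theorem 1 ii), there are strata
$Z'\subset Z$ such that $S=M_Z$ is a curve and $M_{Z'}$ is a point. Since
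some section of $\A$ does not vanish at $M_{Z'}$, we have
$h^0(S,\A)\geq1$. By Theorem 1 i) and the Riemann-Roch formula on the
integral curve $S$,
$$c(dk\la)\geq h^0(S,\A^d)=\chi(S,\A^d)
=h^0(S,\A)+(d-1)\deg(\A|_S)\geq d .$$
If $\la$ is regular, then $S$ is normal and unirational. So
$S\simeq\mathbb P^1$, and $h^0(S,\A^d)\geq d+1$.
\end{proof}

\begin{rems}
1) In type $A$ we have $k=1$. Theorem 3 then contains the saturation
theorem [KT], and also Fulton's conjecture [KTW] for regular weights. This
agrees with Theorem 2, since in type $A$ any $r$ independent roots span
$Q$.

2) Some dilation is needed in general. Let $G$ be of a type other than $A$
or $C$ (with $B_2=C_2$), let $\theta$ be the highest root, and take
$\la=(\theta,\theta,\theta)$. Then $c(\la)=1$, the invariant being
$\sigma=\kappa([x,y],z)$, where $\kappa$ is the Killing form. The
invariants $\sigma^2$ and $\kappa(x,y)\kappa(y,z)\kappa(z,x)$ of weight
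$2\la$ are independent. Indeed, the second is non-zero, and it vanishes at
the triple $(e_{12},e_{23},e_{31})$ of a subalgebra $\mathfrak{sl}_3$
generated by long root vectors, whereas $\sigma$ does not. So
$c(2\la)\geq2$.

3) For singular weights we have not proved that the curve $M_Z$ can be
chosen normal. This is the only source of the factor $2$ in the hypothesis
$c(2k\la)=1$, and we do not know whether it can always be removed.
\end{rems}

\section{References}

\noindent{\bf [A]} {\sc F. Ambro}, Quasi-log varieties, {\em Proc. Steklov
Inst. Math.}, {\bf 240} (2003).

\noindent{\bf [Be]} {\sc P. Belkale}, Geometric proof of a conjecture of
Fulton, {\em Adv. Math.}, {\bf 216} (2007).

\noindent{\bf [BeK]} {\sc P. Belkale, S. Kumar}, Eigencone, saturation and
Horn problems for symplectic and odd orthogonal groups, {\em J. Algebraic
Geom.}, {\bf 19} (2010).

\noindent{\bf [BKR]} {\sc P. Belkale, S. Kumar, N. Ressayre}, A
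generalization of Fulton's conjecture for arbitrary groups, {\em Math.
Ann.}, {\bf 354} (2012).

\noindent{\bf [Bo]} {\sc J.-F. Boutot}, Singularit\'es rationnelles et
quotients par les groupes r\'eductifs, {\em Invent. Math.}, {\bf 88}
(1987).

\noindent{\bf [BrK]} {\sc M. Brion, S. Kumar}, {\em Frobenius splitting
methods in geometry and representation theory}, Birkh\"auser (2005).

\noindent{\bf [CC]} {\sc C. Contou-Carr\`ere}, Le lieu singulier des
vari\'et\'es de Schubert, {\em Adv. Math.}, {\bf 71} (1988).

\noindent{\bf [Deo]} {\sc V. Deodhar}, On some geometric aspects of Bruhat
orderings I, {\em Invent. Math.}, {\bf 79} (1985).

\noindent{\bf [F]} {\sc O. Fujino}, {\em Foundations of the minimal model
program}, MSJ Memoirs 35 (2017).

\noindent{\bf [G]} {\sc S. Gaussent}, The fibre of the Bott-Samelson
resolution, {\em Indag. Math.}, {\bf 12} (2001).

\noindent{\bf [GL]} {\sc S. Gaussent, P. Littelmann}, LS galleries, the
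path model, and MV cycles, {\em Duke Math. J.}, {\bf 127} (2005).

\noindent{\bf [GS]} {\sc A. Goncharov, L. Shen}, Geometry of canonical
bases and mirror symmetry, {\em Invent. Math.}, {\bf 202} (2015).

\noindent{\bf [HS]} {\sc J. Hong, L. Shen}, Tensor invariants, saturation
problems, and Dynkin automorphisms, {\em Adv. Math.}, {\bf 285} (2015).

\noindent{\bf [KM]} {\sc M. Kapovich, J. Millson}, A path model for
geodesics in Euclidean buildings and its applications to representation
theory, {\em Groups Geom. Dyn.}, {\bf 2} (2008).

\noindent{\bf [KLS]} {\sc A. Knutson, T. Lam, D. Speyer}, Projections of
Richardson varieties, {\em J. Reine Angew. Math.}, {\bf 687} (2014).

\noindent{\bf [KT]} {\sc A. Knutson, T. Tao}, The honeycomb model of
$GL_n(\mathbb C)$ tensor products I, {\em J. Amer. Math. Soc.}, {\bf 12}
(1999).

\noindent{\bf [KTW]} {\sc A. Knutson, T. Tao, C. Woodward}, The honeycomb
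model of $GL_n(\mathbb C)$ tensor products II, {\em J. Amer. Math. Soc.},
{\bf 17} (2004).

\noindent{\bf [Ko]} {\sc J. Koll\'ar}, {\em Singularities of the minimal
model program}, Cambridge University Press (2013).

\noindent{\bf [Ku08]} {\sc S. Kumar}, Descent of line bundles to GIT
quotients of flag varieties by maximal torus, {\em Transform. Groups},
{\bf 13} (2008).

\noindent{\bf [Ku14]} {\sc S. Kumar}, A survey of the additive eigenvalue
problem, {\em Transform. Groups}, {\bf 19} (2014).

\noindent{\bf [KS]} {\sc S. Kumar, K. Schwede}, Richardson varieties have
Kawamata log terminal singularities, {\em Int. Math. Res. Not.} (2014).

\noindent{\bf [O]} {\sc OpenAI}, Tensor saturation for even spin groups,
preprint, September 2026, github.com/openai/math.

\noindent{\bf [S]} {\sc S. Sam}, Symmetric quivers, invariant theory, and
saturation theorems for the classical groups, {\em Adv. Math.}, {\bf 229}
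(2012).

\noindent{\bf [So]} {\sc E. Sommers}, A generalization of the Bala-Carter
theorem for nilpotent orbits, {\em Int. Math. Res. Not.} (1998).

\end{document}
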